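\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{inttheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\val}{val}
\def\KK{\mathbb{K}}
\def\ZZ{\mathbb{Z}}
\def\C{\mathcal{C}}
\def\G{\mathcal{G}}
\def\P{\mathcal{P}}

\title{An infinite periodic group of type $F_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an infinite residually finite $2$-group whose classifying space has finitely many cells in every dimension. It is the adjoint group of a graded nil algebra. To obtain that algebra, we build a tower of algebras in which each one simulates the next, together with its higher syzygies.
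\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The study of finiteness conditions on periodic groups goes back to Burnside \cite{Bu}, who asked whether a finitely generated periodic group has to be finite. Golod \cite{Go} obtained the first counterexample from a nil algebra, and very different ones were found by Novikov and Adian \cite{NA} and by Grigorchuk \cite{Gr}. The finitely presented case took much longer. Ol'shanskii and Sapir \cite{OS} constructed finitely presented groups that are infinite periodic by cyclic, and Ivanov-Pogodaev and Kanel-Belov \cite{IK} constructed an infinite finitely presented nil semigroup. An infinite finitely presented periodic group appeared in 2026 in a preprint of OpenAI \cite{O1}. It is a Steinberg group over a finitely presented algebra with nil augmentation ideal, and it is virtually a residually finite $2$-group \cite{O2}.

Finite generation and finite presentation are the first two of Wall's conditions $F_m$, and one may ask Burnside's question for each of them. Its strongest form concerns groups of type $F_\infty$, which have a classifying space with finitely many cells in each dimension. As far as we know, no published construction of an infinite periodic group goes beyond type $F_2$.

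\medskip

In this paper, we settle the strongest form of the question.

\begin{inttheorem}[\ref{thm:main}]
There is a finitely presented graded $\mathbb{F}_2$-algebra $B$ such that $1+B_+$ is an infinite residually finite $2$-group of type $F_\infty$.
\end{inttheorem}

Like the algebra of \cite{O1}, ours is the bottom of a tower defined by the fixed-point method of Durand, Romashchenko and Shen \cite{DRS}. The use of commuting square-zero variables and of weighted automata to prove nilpotence also appears in \cite{O1}, and our clocks are akin to the phases of \cite{O2}. Higher finiteness brings three further difficulties.

First, simulating a relation by a computation creates unwanted syzygies, and these accumulate along the tower. We use a different simulation, in which constraints are imposed by truncated inclusion--exclusion. It makes the $j$th algebra Koszul up to homological degree about $j$.

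Second, finiteness properties of $\GL_n(R)$ depend on the higher $K$-groups of $R$. We compute these in a range by trace methods.

Third, this gives type $F_m$ only when $n$ is large compared to $m$, while we need one group for all $m$. We show that $1+B_+$ is commensurable with groups of ``sandwich matrices'' of large rank over infinitely many algebras of the tower. These groups inherit the finiteness properties of general linear groups.

\subsection*{Layout. }
Section~\ref{sec:recoll} collects the notions and results that we need. In Section~\ref{sec:local}, we turn complexes with long-range differentials into cobar constructions. Section~\ref{sec:sim} describes one step of the simulation. In Section~\ref{sec:tower}, we assemble the tower and study its nilpotence and its $K$-theory. Section~\ref{sec:groups} treats the groups and proves the theorem.

\subsection*{Conventions. }
The ground field is $\KK=\mathbb{F}_2$, so there are no signs. Unless otherwise specified, an algebra $R$ is a weight graded quotient of the path algebra of a finite quiver with arrows of weight $1$. Paths are composed from left to right. Tensor products of bimodules are taken over the weight zero parts, and $\Tor^R$ means $\Tor^R(R_0,R_0)$. The word \emph{degree} refers to homological degree. A complex is \emph{$m$-discrete} if $H_i=0$ for $1\le i\le m$, and \emph{discrete} if this holds for all $m$.

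\section{Recollections}\label{sec:recoll}

We refer to \cite{Br82} for finiteness properties of groups, and to \cite{LV} for cobar constructions and minimal models.

\subsection{Finiteness properties}
A group is of type $F_m$ if it has a classifying space with finite $m$-skeleton. It is of type $F_\infty$ if and only if it is of type $F_m$ for all $m$. These properties are commensurability invariants. For $m\ge2$, type $F_m$ is equivalent to finite presentation together with type $FP_m$.

We use Brown's criterion \cite{Br87}: a group is of type $F_m$ if it acts cocompactly on an $(m-1)$-connected complex and the stabiliser of each $k$-cell, $k\le m$, is of type $F_{m-k}$.

\subsection{Cobar constructions}
A \emph{category with zero} $\C$ has finitely many objects and finitely many morphisms of each length $\ell\ge1$. The product of two composable morphisms is either $0$ or a morphism of the total length, and it is associative.

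The \emph{cobar construction} $\Omega\C$ is the dg path algebra with an arrow $[z]$ of weight $\ell$ and degree $\ell-1$ for each morphism $z$ of length $\ell$, and with
$$d[z]=\sum_{z'z''=z}[z'][z''].$$
We put $A(\C)=H_0(\Omega\C)$.

A \emph{marking} assigns to each morphism of length $\ell$ a word in $\{0,1\}^\ell$, so that nonzero products correspond to concatenation. Then $\Omega\C$ is graded by these \emph{mark words}.

For example, let $\G_r$ have one object. Its morphisms of length $\ell$ are pairs of a commutative monomial of length $\ell$ in $r$ variables and a mark word $0^{\ell}$ or $0^{\ell-1}1$. A product is $0$ exactly when the first mark word ends in $1$. Polynomial rings are Koszul, so $\Omega\G_r$ is discrete. To describe $\Gamma_r=A(\G_r)$, cut a mark word $\omega$ after each $1$. If the parts have lengths $\ell_i$, then
$$(\Gamma_r)_\omega=\bigotimes_i\Lambda_{\ell_i},\qquad \Lambda=\KK[x_1,\dots,x_r]/(x_1^2,\dots,x_r^2).$$
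For algebras graded by mark words, we write $A\circ\Gamma=\bigoplus_\omega A_\omega\otimes_\KK\Gamma_\omega$.

\begin{definition}
An algebra $R$ is \emph{$m$-Koszul} if $\Tor_i^R$ is concentrated in weight $i$ for $i\le m+2$.
\end{definition}

Such an algebra is quadratic, hence finitely presented. Recall that the generators of degree $i$ of the minimal model of $R$ form the space $\Tor^R_{i+1}$.

\begin{lemma}\label{lem:koszul}
Suppose that $\Omega\C$ is $m$-discrete. Then $A(\C)$ is $m$-Koszul. If $\C$ is marked, the same is true of $B=A(\C)\circ\Gamma_r$, and of $S\oplus B_+$ for every unital subalgebra $S\subset B_0$. This also holds with hypothesis and conclusion restricted to weights at most $n$.
\end{lemma}

\begin{proof}
The dg algebra $\Omega\C\circ\Omega\G_r$ is $m$-discrete, with $H_0=B$. It is free on the pairs of words having no common cut. So its generators of degree $i$, like those of $\Omega\C$, have weight at most $i+1$. Adding generators of degree at least $m+2$ turns these dg algebras into resolutions. This gives the claims for $A(\C)$ and $B$.

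Finally, split the bar complex of $B_+$ over $S$ according to the junctions at which the vertices of $B$ do not match. It becomes a sum of tensor products of summands of the bar complex over $B_0$.
\end{proof}

\begin{lemma}\label{lem:frozen}
Suppose that $\Omega\C$ is discrete in weights at most $\ell$. Declare each of the points $1,\dots,\ell-1$ to be cut, uncut or free. Consider the span of the words of weight $\ell$ that obey these declarations. Grade it by the number of free points that are uncut, and let the differential cut only at free points. This complex is discrete.
\end{lemma}

\begin{proof}
If no point is declared uncut, the complex is a tensor product of components of $\Omega\C$. In general, use induction and the exact sequences
$$0\to(u\text{ cut})\to(u\text{ free})\to(u\text{ uncut})[1]\to0.\qedhere$$
\end{proof}

\subsection{Algebraic $K$-theory}
The \emph{Volodin space} $X_n(R)\subset B\GL_n(R)$ is the union of the classifying spaces of the unitriangular groups, taken over all orderings of $\{1,\dots,n\}$. Let $V_n(R)$ be its induced $\GL_n(R)$-covering. We use the following results.

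\begin{itemize}
\item[(K1)] If $R$ is semilocal and $n\ge i+2$, then $\pi_iV_n(R)\cong K_{i+1}(R)$ \cite{Su81,Su82}. For $n\ge3$, the kernel of $\mathrm{St}_n(R)\to E_n(R)$ is $K_2(R)$ \cite{vdK}.
\item[(K2)] If $R$ is a finitely presented ring and $n\ge4$, then $\mathrm{St}_n(R)$ is finitely presented \cite[Thm.~3]{KM}.
\item[(K3)] The fibre $K^{\rm inv}$ of the trace $K\to TC$ is invariant under nilpotent extensions \cite{DGM} and satisfies excision \cite{LT}. The functor $TC$ lowers the connectivity of a $2$-complete cyclotomic spectrum by at most one \cite[\S2]{CMM}.
\item[(K4)] Each element of the kernel of $K_i(R[t])\to K_i(R)$, $t\mapsto0$, is killed by the transfer to $K_i(R[t^N])$ for all large $N$ \cite{St,We}.
\item[(K5)] The groups $K_i(\KK)$, $i\ge1$, are finite \cite{Qu}.
\end{itemize}

\section{Local systems and their algebras}\label{sec:local}

In this section, we consider complexes whose differential changes a word along a long window. We replace each such change by a sweep of a head across the window.

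We view $\ZZ$ as the vertex set of a line whose edge $t$ joins $t-1$ to $t$.

\begin{definition}
A \emph{local system} consists of the following data, invariant under some nonzero translation.
\begin{enumerate}
\item A set of \emph{tokens}. A token $\tau$ has a \emph{window}, made of the edges $l_\tau,\dots,r_\tau$, where $l_\tau<r_\tau$, and the vertices between them. The sets $O_t=\{\tau: l_\tau=t\}$ and $D_t=\{\tau:r_\tau=t\}$ are finite.
\item Finite sets $E_t$ and $V_t$ of \emph{states} of edge $t$ and vertex $t$, with maps $e\mapsto e^-\in V_{t-1}$ and $e\mapsto e^+\in V_t$. A state $x$ has a set $S(x)$ of \emph{active} tokens, whose windows contain the edge or vertex concerned. We require $S(e^-)=S(e)\setminus O_t$ and $S(e^+)=S(e)\setminus D_t$.
\item Partial self-maps $\alpha_\tau$ of each $E_t$ and $V_t$, which commute as partial maps. Outside the window of $\tau$, the map $\alpha_\tau$ is the identity. Inside, it is defined only on states where $\tau$ is inactive, and it adds $\tau$ to the active set. If $\alpha_\tau e$ is defined, then $(\alpha_\tau e)^\pm=\alpha_\tau(e^\pm)$.
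\end{enumerate}
\end{definition}

We write $\alpha_U$ for the composite over $\tau\in U$. We write $x\preceq y$ if $y=\alpha_Ux$ for $U=S(y)\setminus S(x)$. A \emph{path} is a sequence of edge states with $e_t^+=e_{t+1}^-$. The maps $\alpha_U$ act on paths edge by edge.

For $v\in V_{t_0}$ and $v'\in V_{t_1}$, let $\P(v,v')$ be spanned by the paths from some $u\preceq v$ to $v'$. The degree of a path $\gamma$ is the number of its active tokens $\tau$ with $r_\tau\le t_1$. We put $d\gamma=\sum\gamma'$, summing over these $\tau$ and all $\gamma'$ with $\alpha_\tau\gamma'=\gamma$.

Suppose that $\gamma'\in\P(v',v'')$ starts at $u'$, with $v'=\alpha_Uu'$. The product $\gamma\gamma'$ is the sum of the concatenations $\tilde\gamma\gamma'$, where $\tilde\gamma$ ends at $u'$ and $\alpha_U\tilde\gamma=\gamma$. Since the $\alpha_\tau$ commute, $\P$ is a dg category.

We now define a category with zero $\C$. Its objects over $t$ are pairs $(v,P)$ with $v\in V_t$ and $P\subset O_t\setminus S(v)$. There are two kinds of morphisms.
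\begin{itemize}
\item A \emph{vertical} morphism $(v,P)\to(v',P')$ joins distinct objects with $v'\preceq v$ and $P'\subset P$.
\item A \emph{horizontal} morphism $(e;v')\colon(e^-,\varnothing)\to(v',O_t\setminus S(e))$ is given by $e\in E_t$ and $v'\preceq e^+$.
\end{itemize}
Vertical morphisms compose as in a poset, and two horizontal ones have product $0$. The other products are
\begin{align*}
\bigl((\alpha_Ue^-,P)\to(e^-,\varnothing)\bigr)\cdot(e;v')&=(\alpha_Ue;v')\ \text{ if }P=\varnothing,\ \text{ and }0\text{ otherwise},\\
(e;v')\cdot\bigl((v',P')\to(v'',P'')\bigr)&=(\alpha_{P'\setminus P''}e;v'').
\end{align*}
An undefined expression means $0$. Associativity follows from the commutation of the $\alpha_\tau$.

Choose $p(t)$ with $p(t)-p(t-1)=1+|O_t|$. The \emph{position} of $(v,P)$ is $p(t)-|S(v)|-|P|$, and lengths are differences of positions. Thus $(e;v')$ has length $1+|S(e)|-|S(v')|$. Dividing by the translation gives finitely many objects. We always compute with lifts to $\ZZ$.

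\begin{theorem}\label{thm:linear}
There is a multiplicative chain map $\phi\colon\Omega\C((v,P),(v',P'))\to\P(v,v')$, which is a quasi-isomorphism if $t_0<t_1$. If $t_0=t_1$, its source is discrete. In that case $H_0=\KK$ when $v'\preceq v$ and $P'\subset P$, and $H_0=0$ otherwise.
\end{theorem}

\begin{proof}
Send a vertical morphism of length $1$ to the trivial path, send $(e;e^+)$ to $e$, and send all other generators to $0$. There are three nontrivial cases of the identity $\phi d=d\phi$.

For a vertical morphism of length $2$, the two factorisations cancel. For $(e;e^+)$, the surviving factorisations split off one token of $D_t$ on the left, and they give $de$. Finally, let $e^+=\alpha_\tau v'\ne v'$. The factorisation of $(e;v')$ through $(e;e^+)$ gives the sum of all $e'$ with $\alpha_\tau e'=e$ and $e'^+=v'$. Each such $e'$ occurs once more, by splitting off $\tau$ on the left if $\tau\notin O_t$ and on the right if $\tau\in O_t$.

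Intervals in the poset of vertical morphisms are Boolean. The complex of ordered partitions of a finite set has homology $\KK$ in degree $0$, which settles the case $t_0=t_1$.

Otherwise, filter both sides by $\sum_t|S(e_t)|$. The associated graded differential vanishes on $\P$, and on $\Omega\C$ it preserves the edge states $e_t$. After the edge $e_t$, a word passes from $(e_t^+,O_t\setminus S(e_t))$ to the source of the next horizontal morphism, or to $(v',P')$. On the way it discards a set $H$ of tokens, with active part $U$. It does so by an ordered partition $(H_0|H_1|\cdots)$ of $H$. Here $H_0\subset U$ is the possibly empty part absorbed in the horizontal morphism.

Taking homology for fixed $H_0$ leaves the augmented chain complex of the simplex on $U$. This is acyclic unless $U=\varnothing$. So the graded homology has a basis indexed by the paths of $\P(v,v')$, and $\phi$ sends each basis element to its path.
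\end{proof}

\section{Simulation of syzygies}\label{sec:sim}

In this section, we encode a given algebra by a local system. We fix $m\ge1$ and put $W=m+2$.

\subsection{Boxes}
A \emph{box} is an integer interval $[a,b]$ with $2\le b-a\le W$. A \emph{slider} is a variable with values $0,\frac12,1,\frac32,2$, viewed as the cells of the segment $[0,2]$.

Give each box a slider. A setting $\lambda$ is \emph{laminar} if any two boxes with nonzero sliders are nested or have disjoint interiors. A box is \emph{deep} if its slider equals $2$. The \emph{rooms} of $\lambda$ are the maximal deep boxes and the unit intervals lying in no deep box.

For a weight graded dg algebra $R$, put
$$\Sigma_n(R)=\bigoplus_\lambda\ \bigotimes_{\text{rooms }[a,b]}R_{b-a},$$
where $\lambda$ runs over the laminar settings on $[0,n]$. Each half-integer value adds $1$ to the degree. The differential is that of $R$, plus the replacement of a half-integer by its two neighbours. When rooms merge, their factors are multiplied. This is a variant of the Boardman--Vogt construction \cite{BV}.

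\begin{lemma}\label{lem:boxes}
\begin{enumerate}
\item Divide $[0,n]$ into pieces of length at most $W$. The laminar settings in which every piece lies in a room form a contractible complex.
\item If an algebra $R$ is $m$-Koszul in weights at most $n$, then $\Sigma_n(R)$ is $m$-discrete, and multiplication identifies its $H_0$ with $R_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rooms are unions of pieces, so we may first scale to $0$ the sliders of all boxes that are not unions of pieces. Next move to $2$ the sliders of the pieces, and then scale all other sliders to $0$. This proves (1).

The functor $\Sigma_n$ preserves quasi-isomorphisms, so we may replace $R$ by its minimal model $T(Z)$. Filter by the degree in $T(Z)$ and apply (1) to each word. We find that $\Sigma_n(T(Z))$ is quasi-isomorphic to the weight $n$ part of the subalgebra generated by the generators of weight at most $W$. This subalgebra agrees with $T(Z)$ in degrees at most $m+1$.
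\end{proof}

\subsection{The local system}\label{subsec:system}
Let $\C'$ be a marked category with zero. Suppose that its objects have positions in $\ZZ/L'$, and that a morphism increases the position by its length. Let $L$ divide $L'$, and put $B'=A(\C')\circ\Gamma_{r'}$. We call $\C'$ and $\G_{r'}$ the \emph{layers} $s=1$ and $s=2$. We fix binary codes, all of the same size, for their morphisms of length at most $W$.

Divide the line into \emph{blocks} of $\zeta$ edges, with $\zeta$ large. The ends of the blocks are called \emph{bonds} and are numbered by integers. From now on $[a,b]$ denotes the interval between two bonds. We introduce the following variables, each with a window.

\begin{itemize}
\item Each box $[a,b]$ has a slider, with window $[a-W,b+W]$.
\item Each bond $u$ has two sliders $\beta^1_u,\beta^2_u$, with window $[u-W,u+W]$. They cannot take the value $2$.
\item Each block has two bits $\mu$ and $\nu$. The window of $\nu$ is the block.
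\item For each layer $s$ and each $[u,v]$ with $1\le v-u\le W$ there is a \emph{field}. It consists of a bit $\varepsilon$ with window $[u,v]$ and the bits of a code.
\item For each layer $s$ and all $u<v\le w\le u+W$ there is a \emph{check}. It has \emph{certificate} bits, and a Boolean \emph{switch} for each of its clauses, which are described below. The windows of the switches begin in the first half of the block $[u,u+1]$, at distinct edges. They all end at the bond $w$.
\end{itemize}

The window of every other bit is a single edge in the second half of the first block concerned, and these edges are distinct. Bits of fields and certificates have a third value, ``off''.

Each check has a \emph{condition}.
\begin{itemize}
\item For $v=w$, it concerns the field on $[u,v]$. If $\varepsilon=0$, the code is zero. If $\varepsilon=1$, it codes a morphism of layer $s$ and length $v-u$, whose mark word is spelled by the bits $\mu$. For $s=1$, the source position $p$ of that morphism is congruent to $u$ modulo $L$. Also, the block of $[u,v]$ ending at $u+i$ has $\nu=1$ exactly when $p+i=0$ in $\ZZ/L'$.
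\item For $v<w$, suppose that the fields on $[u,v]$ and $[v,w]$ hold morphisms. Then these are composable, and the field on $[u,w]$ holds their product, with $\varepsilon=0$ standing for $0$.
\end{itemize}

A \emph{clause} forbids one assignment to at most three bits, taken from the certificate and the bits read by the condition. The clauses have period $L$ blocks. They are \emph{correct} if the number of certificates violating no clause is $1$ when the condition holds and $0$ when it fails. The following construction makes sense for arbitrary clauses.

We impose these constraints.
\begin{itemize}
\item[(C1)] The box sliders are laminar.
\item[(C2)] If $\beta^s_u\ne0$, then $u$ is interior to a deep box.
\item[(C3)] A field or check is \emph{on} exactly when $\beta^s=0$ at its bonds $u,v$ (and $w$), and its interval lies in a room. Each of its own bits is ``off'' exactly when it is not on.
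\item[(C4)] A field that is on has $\varepsilon=1$ if $\beta^s\ne0$ at all its interior bonds. It also has $\varepsilon=1$ if it lies in a field of the same layer with $\varepsilon=1$.
\item[(C5)] If a switch is set, then its check is on and each bit of its clause has the forbidden value. No $m+2$ switches of one check are set.
\end{itemize}

We read (C3) and (C5) as separate constraints for each bit. Then the variables of each constraint share an edge. A \emph{state} of an edge or vertex is an assignment to the variables whose windows contain it, satisfying all constraints among them.

Each switch has one token, whose map $\alpha$ sets it. Each slider has two tokens, whose maps are $0,1\mapsto\frac12$ and $1,2\mapsto\frac32$. These maps also turn off the bits required by (C3), and they are undefined if the result is not a state. A token has the window of its variable, which contains the windows of all bits that it changes.

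Suppose that activating a set of tokens simultaneously takes a state $x$ to a state $z$. Then activating a subset also gives a state $y$. This is immediate except for the first part of (C4). A field of $y$ to which that part applies lies in such a field of $z$. So it has $\varepsilon=1$ by the second part of (C4) for $x$. Hence the $\alpha_\tau$ commute, and we have a local system.

Finally, we add to every $O_t$ a set of $q$ \emph{dummy} tokens that are never active. Let $\C$ be the resulting category, modulo translation by $L$ blocks. Let $\kappa=p(t+\zeta)-p(t)$ be the weight of a block. The objects of $\C$ have positions in $\ZZ/L\kappa$.

\subsection{Homology of the simulation}
A path over the \emph{range} of edges $t_0<t\le t_1$ is an assignment to the variables whose windows meet the range, subject to the constraints among them. We call these variables \emph{visible}. We write $B'_{[a,b]}$ for the part of $B'_{b-a}$ that starts at positions congruent to $a$ modulo $L$.

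\begin{theorem}\label{thm:sim}
Suppose that the clauses are correct and that $\Omega\C'$ is $(m+1)$-discrete in weights at most $n$. If the range contains at most $n$ full blocks, then $\P(v,v')$ is $m$-discrete.
\end{theorem}

\begin{proof}
Call a slider \emph{free} if its window lies in the range. Put $a_0=\lceil t_0/\zeta\rceil+W$ and $b_0=\lfloor t_1/\zeta\rfloor-W$. The free sliders are those of the boxes and bonds in $[a_0,b_0]$. We simplify the complex in four steps.

\emph{The other sliders.} A visible slider that is not free is fixed by $v$ or $v'$, with one exception. The exception is a slider that has a half-integer value in $v$ and whose window ends in the range.

If that value is $\frac12$, the slider takes the values $0,\frac12,1$ on paths. The constraints do not distinguish $\frac12$ from $1$. So the quotient by the subcomplex where the slider is $0$ is the cone of an isomorphism. Likewise, for the value $\frac32$ we may pass to the subcomplex where the slider is $2$, which is zero for a bond slider. Thus we may assume that all sliders that are not free are fixed.

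\emph{The switches.} Call a clause \emph{live} if the window of its switch ends in the range, and either that window begins in the range or the switch is set in $v$. All other switches are fixed. Say that a path \emph{violates} a clause if the check is on and all visible bits of the clause have the forbidden values.

The paths violating a live clause span a subcomplex. Filter it by the number of active slider tokens. A graded summand is obtained by fixing everything except the live switches. It is a tensor product over the checks. The factor for one check is the complex of subsets, of size at most $m+1$, of its violated live clauses. Here we use that the switches of a check end together, so a check with a live clause has no other switches set.

For a nonempty set of clauses, this factor has homology only in degree $m+1$. So dividing by our subcomplex does not change $H_{\le m}$. In the quotient, no live switch is set and no live clause is violated.

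\emph{The bond sliders.} Filter by the number of active box tokens. For fixed box sliders, the complex is a tensor product over the rooms. A room not contained in the range has no free interior bond, so its factor lies in degree $0$.

In a room $[a,b]$ contained in the range, all clauses are live. Cut it, in layer $s$, at the bonds with $\beta^s=0$. By (C4) and correctness, its bits amount to a word of $\Omega\C'$ and a word of $\Omega\G_{r'}$ with these cuts. The two words have the same mark word, and the first starts at a position congruent to $a$ modulo $L$.

For a free bond slider, cancel the value $\frac32$ against $1$. What remains is the map from $\frac12$ to $0$, which is the cobar differential at that bond. The complex $\Omega\C'$ is discrete in weights at most $b-a$, since $b-a\le m+2$. By Lemma~\ref{lem:frozen} and the K\"unneth formula, the factor of the room is discrete. If all its interior bonds are free, its $H_0$ is $B'_{[a,b]}$. We replace each factor by its $H_0$.

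\emph{The box sliders.} Cut $[a_0,b_0]$ into segments at the endpoints of the nonzero boxes that are not free. By (C1), a free box can be nonzero only if it lies in a segment. So the complex is the tensor product of a space in degree $0$ and one factor for each segment.

Inside a fixed deep box, the free box sliders change nothing else. The factor is then discrete by Lemma~\ref{lem:boxes}(1).

On any other segment $[a,b]$, making a box deep merges rooms. The newly required bits exist, uniquely, exactly when the words in these rooms are composable. So the induced map is multiplication. The factor is therefore the summand of $\Sigma_{b-a}(\KK^L\oplus B'_+)$ that starts at position $a$. By Lemmas~\ref{lem:koszul} and~\ref{lem:boxes}(2), it is $m$-discrete, with $H_0=B'_{[a,b]}$.
\end{proof}

Assume now that the hypotheses hold for all $n$, and put $A=A(\C)$. The proof also describes $A$.

A \emph{wall} of a path is a bond interior to no nonzero box. Let a path of degree $0$ have walls $a<b$ in $[a_0,b_0]$. Its \emph{value} on $[a,b]$ is $0$ if a bond slider is nonzero or a clause is violated there. Otherwise it is the product in $B'$ of the letters held by the unit fields. By the last three steps of the proof, the class of the path depends on its part over $[a,b]$ only through the value, and the dependence is linear.

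Call a path \emph{plain} if all sliders are $0$ and it spells a word of $B'$ with correct certificates.

\begin{proposition}\label{prop:structure}
Each object $o$ determines bonds $a(o)$ and $b(o)$, within $2W$ blocks to its right and left, and finite-dimensional spaces $X_o$ and $Y_o$, with the following properties.
\begin{enumerate}
\item If at least $4W$ full blocks separate $o$ from $o'$, then $oAo'=X_o\otimes B'_{[a(o),b(o')]}\otimes Y_{o'}$.
\item For $f\in A$, the product $f(x\otimes b\otimes y)$ lies in $X\otimes B'b\otimes y$, and $(x\otimes b\otimes y)f$ lies in $x\otimes bB'\otimes Y$. There is a trilinear map $\langle y,f,x'\rangle\in B'$ with
\begin{equation}\label{eq:sandwich}
(x\otimes b\otimes y)\,f\,(x'\otimes b'\otimes y')=x\otimes b\langle y,f,x'\rangle b'\otimes y'.
\end{equation}
\item For $0\le c\le\zeta/2$, the span of $\langle Y,A_c,X\rangle$ contains $B'_{2W+1}$.
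\item A plain path between two bonds that spells a nonzero element of $B'$ is nonzero in $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Perform the first step of the preceding proof. Let $a(o)$ be the maximum of $a_0$ and the right ends of the nonzero boxes that begin before $a_0$. Define $b(o')$ symmetrically. Then $[a(o),b(o')]$ is a segment lying in no fixed nonzero box. The factors to its left depend only on $o$, and those to its right only on $o'$. With Theorem~\ref{thm:linear}, this gives (1).

Multiplying a path on either side leaves its part over $[a(o),b(o')]$ unchanged, and both ends of that interval remain walls. So the middle segment of a nonzero product contains this interval. This gives the first assertion of (2). For \eqref{eq:sandwich}, let $\langle y,f,x'\rangle$ be the value of the product between the two middle segments.

For (3), take a plain path spelling a word of length $2W+1$. Factor it at two objects inside its middle block whose positions differ by $c$. For (4), the class of the path is a tensor product of values of subwords, all of which are nonzero.
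\end{proof}

\section{A tower of nil algebras}\label{sec:tower}

In this section, we apply the simulation to its own output.

\subsection{The fixed point}
Let $s_0$ be large and put $s_{j+1}=2^{s_j}$. For $j\ge1$ we take
$$m=j,\qquad W_j=j+2,\qquad T_j=2^{s_j^2},\qquad \zeta_j=T_j^4,\qquad q_j=s_j^4,\qquad L_j=6^{s_{j-1}^6}.$$
We shall define categories $\C_j$ as in Section~\ref{subsec:system}, with codes of $s_{j+1}^7$ bits and block weight $\kappa_j$.

For odd $j$, all mark words consist of ones, and $r_j=1$.

For even $j$, we put $r_j=L_{j+1}\kappa_j$. In each block, consider the position $p(t)$ of the middle vertex $t$. A morphism starting before this position and ending at or after it lies over that block, because $|S(v)|+|P|$ is much smaller than $\zeta_j$. So its states contain the bit $\nu$ of the block. We use $\nu$ as the mark of the unit step ending at this position, and $0$ for all other steps. This is a marking.

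Put $A_j=A(\C_j)$ and $B_j=A_j\circ\Gamma_{r_j}$. Thus $B_j=A_j$ for odd $j$. Let $C_j$ be the algebra obtained like $A_j$, but without dummy tokens. From now on these subscripts denote levels, and we write $(B_j)_w$ for a weight component.

\begin{lemma}\label{lem:fixed}
The clauses can be chosen so that, for every $j$, those of $\C_j$ are correct for $\C'=\C_{j+1}$, $r'=r_{j+1}$ and $L'=L_{j+1}$. The numbers of objects and arrows of $C_j$, $A_j$ and $B_j$ are at most $2^{s_j^3}$, $2^{s_j^5}$ and $2^{s_j^7}$ respectively.
\end{lemma}

\begin{proof}
Let $\mathsf N$ be any deterministic Turing machine. For a check of level $j$, take the standard circuit that simulates $T_j$ steps of $\mathsf N$. The input of $\mathsf N$ consists of its own text, $s_0$, $j$, the indices of the check modulo translation by $L_j$, and the bits read by the condition.

The certificate lists the gate values. The clauses forbid a wrong gate value and a rejecting output. There are $O(T_j^2)$ clauses, so everything fits in a block when $s_0$ is large. A clause is computable from its number in time polynomial in $s_j$ and the size of $\mathsf N$. This defines categories $\C_j(\mathsf N)$.

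A state is described by its location, a number of small variables that is polynomial in $j$, and the list of set switches. By (C5), this list also has length polynomial in $j$. So objects and morphisms have canonical codes of at most $s_j^3$ bits without dummy tokens, and $s_j^5$ bits with them. Morphisms of $\G_{r_j}$ of length at most $W_j$ need at most $s_j^7$ bits. This gives the stated bounds.

Using the constraints and the formulas of Section~\ref{sec:local}, one can recognise codes and compute lengths, ends, positions, marks and products in polynomial time. Hence there is one machine $\mathsf M$ which, on the input above, decides the condition of the check for $\C'=\C_{j+1}(\mathsf N)$. Its running time is polynomial in $s_{j+1}$ and the size of $\mathsf N$. It never runs $\mathsf N$.

Take $\mathsf N=\mathsf M$. Since $T_j=s_{j+1}^{s_j}$, the machine halts within $T_j$ steps for every $j$ once $s_0$ is large. So the clauses are correct.
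\end{proof}

\begin{proposition}\label{prop:tower}
The complex $\Omega\C_j$ is $j$-discrete, and the algebras $B_j$ and $C_j$ are $j$-Koszul. The algebra $B_1$ is infinite-dimensional.
\end{proposition}

\begin{proof}
A word of $\Omega\C_j$ of weight $w>0$ covers fewer than $w$ full blocks. So Theorems~\ref{thm:linear} and~\ref{thm:sim} prove the first claim by induction on $w$, for all $j$ at once. The same holds without dummy tokens, and Lemma~\ref{lem:koszul} gives the second claim.

For even $j$, the ones in the mark word of a plain path occur with period $r_j$. The corresponding component of $\Gamma_{r_j}$ is nonzero, as it is for odd $j$. By Proposition~\ref{prop:structure}(4), $(B_{j+1})_n\ne0$ implies $(B_j)_{n\kappa_j}\ne0$. Every $B_j$ is nonzero in weight $1$, so $B_1$ is nonzero in arbitrarily large weights.
\end{proof}

For even $j$, Proposition~\ref{prop:structure}(1) also shows the following. Outside ends of bounded length, the mark word of a nonzero homogeneous element of $A_j$ has the form $(0^{r_j-1}1)^k$. We refer to this as \emph{periodicity of marks}.

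\subsection{Sandwiches}
\begin{definition}
An algebra $R$ is a \emph{sandwich} over $B'$ if we are given the following data:
\begin{itemize}
\item a finite-dimensional $(R_0,B'_0)$-bimodule $X$ and $(B'_0,R_0)$-bimodule $Y$;
\item a bimodule map $\langle-,-,-\rangle\colon Y\otimes R\otimes X\to B'$;
\item for some $c$, an embedding of $R_0$-bimodules $X\otimes B'_{\ge c}\otimes Y\subset R_+$, of finite codimension, which does not lower weights and satisfies \eqref{eq:sandwich}.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:sandwich}
For each $j\ge2$, the algebra $B_1$ is a sandwich over $B_j$ such that the span of $\langle Y,1,X\rangle$ contains $(B_j)_{2W_{j-1}+1}$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:structure}, $A_j$ is a sandwich over $B_{j+1}$. Here we take a copy of $X_o$ and of $Y_o$ for each vertex of $B_{j+1}$ with the appropriate position modulo $L_j$.

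Let $j$ be even, and let $b$ be long. The component of $\Gamma_{r_j}$ for the mark word of $x\otimes b\otimes y$ has three factors. The first extends to the first $1$ over $b$, and depends only on the marks of $x$ and the source of $b$. The last begins after the last $1$ over $b$, and depends only on the marks of $y$ and the target of $b$. The middle one is a tensor power of $\Lambda_{r_j}=\KK$.

Absorb the outer factors into $X$ and $Y$. Multiply the pairing by the coefficient of the product of top forms in $\Gamma_{r_j}$; if the marks are not periodic, the product in $A_j$ is already zero. So $B_j$ is a sandwich over $B_{j+1}$. Proposition~\ref{prop:structure}(3) persists, because a product of top forms can be factored at any place.

Sandwiches compose, with pairing $\langle y'',\langle y',f,x'\rangle,x''\rangle$. The last assertion follows by induction from Proposition~\ref{prop:structure}(3), applied with $c=0$ at the first step and with $c=2W_{j-1}+1$ afterwards.
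\end{proof}

\subsection{Nilpotence}
\begin{proposition}\label{prop:nil}
Every square matrix over $(B_j)_+$ is nilpotent. For odd $j$, the same holds over $(C_j)_+$.
\end{proposition}

\begin{proof}
For odd $j$, the algebra $C_j$ is a corner of $B_j$, so it suffices to treat $B_j$.

Adjoin a central variable $z$ of weight $0$. Say that a matrix $F$ over $(B_j)_+[z]$ \emph{terminates} if $(1-F)^{-1}=\sum F^k$ has bounded weight. It suffices to show that all such matrices terminate, since we may then apply this to $zF$. We first pass from level $j$ to level $j+1$ in three steps.

Let $F$ have size $d$ and entries of weight at most $w$, and let $B_j$ have $g$ arrows. Use the prefixes of words as additional indices. Then $(1-F)^{-1}$ is a corner of $(1-F_1)^{-1}$, where $F_1$ has entries of weight $1$ and size at most $d(g+1)^w$.

For even $j$, let an arrow of $\Gamma_{r_j}$ act on $\Lambda$ by multiplication. If its mark is $1$, follow this by the map that sends the top form to $1$ and the other monomials to $0$. This turns $F_1$ into a weight $1$ matrix $F_2$ over $A_j[z]$ which is $2^{r_j}$ times larger. The component of $F_1^{kr_j}$ with mark word $(0^{r_j-1}1)^k$ is a block of the same component of $F_2^{kr_j}$. By periodicity of marks, $F_1$ terminates if $F_2$ does. For odd $j$, put $F_2=F_1$.

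The map $\phi$ sends a word of arrows to a sum of paths of degree $0$. These are the paths whose edge states are $\preceq$ the corresponding edge states of the word. Hence the coefficient of a path $(e_1,\dots,e_k)$ in an entry of $(1-F_2)^{-1}$ has the form $\xi\, T(e_1)\cdots T(e_k)\,\eta$. Here the $T(e)$ are matrices over $\KK[z]$ whose indices record an index of $F_2$, the current object, and the current vertex state. Their product is zero on sequences that are not paths. Put
$$F'=\sum_\pi T(\pi)\val(\pi),$$
where $\pi$ runs over the paths without active tokens that lead from a wall to the next wall, modulo translation, and $\val$ is the value. This is a matrix over $B_{j+1}[z]$ with entries of weights between $1$ and $W_j$.

In a long path of degree $0$, take the first and the last wall at distance at least $4W_j$ blocks from the ends. Fix the path outside these two walls and sum over the part between them. The total value is an entry of a weight component of $(1-F')^{-1}$. So $F_2$ terminates if $F'$ does.

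Iterating, we obtain matrices of size $d_j$ over $B_j[z]$, with entries of weight at most $W_{j-1}$ and
$$\log_2d_{j+1}\le\log_2d_j+s_j^8+r_j .$$
For large even $j$ this gives $\log_2d_j\le s_j$, because $r_{j-1}=1$ and $r_{j-2}\le2^{s_{j-2}^7}$.

For such $j$, write each entry as a sum of terms $u\otimes\gamma_u$, one for each word $u$ in the arrows of $A_j$. Altogether there are at most $2^{2s_j+W_js_j^5}$ terms, which is less than $r_j/W_j-2$. Take a long product of terms whose factor in $A_j$ is nonzero. Its mark word contains $10^{r_j-1}1$. At least $r_j/W_j-2$ of the terms lie over the last $r_j$ of these letters, so two of them coincide. But $\Lambda[z]$ is commutative, and its elements of positive weight have square zero. So the product vanishes, and the matrix terminates.
\end{proof}

\subsection{Clocks and $K$-theory}
\begin{definition}
A \emph{clock} of period $N$ from weight $c\ge1$ on an algebra $R$ is a graded decomposition $I=R_{\ge c}=\bigoplus_{a\in\ZZ/N}I^a$ such that $I^aR\subset I^a$ and $R_wI^a\subset I^{a-w}$.
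\end{definition}

We say that an element of $I^a$ of weight $w$ starts at $a$ and ends at $a+w$. A product of two such elements vanishes unless the first ends where the second starts.

\begin{lemma}\label{lem:clock}
Let $R$ be $m$-Koszul, with a clock of period $N$ from weight $c$. Then $\HH_i(R)_w=0$ whenever $i\le m$, $N\nmid w$ and $w>2c+2m+4$.
\end{lemma}

\begin{proof}
Call a complex of bimodules \emph{small} if its homology in degrees at most $m$ has weights at most $2c+m+2$. The minimal bimodule resolution of $R$ is generated by $\Tor^R$. So $\HH_i(R,Z)_w=0$ for small $Z$ and the given $i$ and $w$.

The cone of $I\otimes^L_RI\to R$ is built from two copies of $R/I$ and a shift of $R/I\otimes_R^LR/I$. Its homology in degrees at most $m+1$ therefore has weights at most $2c+m+2$.

Compute $I\otimes_R^LI$ by the bar complex. It splits as $\bigoplus_{\delta\in\ZZ/N}Z^\delta$. Here $\delta$ is the start of the right factor, minus the end of the left factor, minus the weight between them. Multiplication kills $Z^\delta$ for $\delta\ne0$. So $Z^\delta[1]$ is a summand of the cone, and $Z^\delta$ is small.

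The Hochschild complex with coefficients in $I\otimes^L_RI$ is a cyclic complex with two copies of $I$. It is graded by two such discrepancies, whose sum is $-w$. One of them is nonzero. By symmetry, each part is a summand of a Hochschild complex with small coefficients. So $\HH_i(R,I\otimes^L_RI)_w=0$, and the lemma follows since the cone is small.
\end{proof}

\begin{proposition}\label{prop:K}
The groups $K_i(C_j)$ are finite for $1\le i\le j-2$.
\end{proposition}

\begin{proof}
A clock of period $N$ from weight $c$ on $B_{k+1}$ induces a clock of period $\kappa_kN$ from weight $(c+6W_k)\kappa_k$ on $A_k$. Indeed, for $b\in I^a$, let $x\otimes b\otimes y$ start at $\kappa_ka$ minus the weight of $x$, and use Proposition~\ref{prop:structure}(2). This clock is compatible with mark words, so it passes to $B_k$. The same construction applies to $C_k$.

Put $R=C_j$, and let $\kappa_j$ now denote its block weight. The positions of the vertices at level $k\ge j$ give a clock on $R$ of period $N_k=\kappa_j\cdots\kappa_kL_k$. The clock of period $N_{k+1}$ starts from a weight $c_{k+1}\le7W_k\kappa_j\cdots\kappa_k$. In particular $N_k>2c_{k+1}+2j+4$.

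If $N_j\nmid w$, there are no closed paths of weight $w$. Every other $w>0$ satisfies $N_k\mid w$ and $N_{k+1}\nmid w$ for some $k$. By Lemma~\ref{lem:clock}, $\HH_i(R)$ therefore vanishes in positive weights for $i\le j$.

Hochschild homology is obtained from $THH$ by base change along $THH(\KK)\to\KK$. So $THH_i(R,R_+)=0$ for $i\le j$. By (K3), $K_i(R,R_+)\cong K_i^{\rm inv}(R,R_+)$ for $i\le j-2$.

Let $\Pi$ be the cyclic permutation matrix of size $N$. The homomorphism $a\mapsto a\Pi^w$, $a\in R_w$, induces a natural operation $\theta_N$ on $K$ and $K^{\rm inv}$ of graded rings, as in \cite{We}. It is the composite of $a\mapsto at^w$, the transfer to $R[t^N]$, and $t^N\mapsto1$. By (K4), each $x\in K_i(R,R_+)$ is killed by $\theta_N$ for large $N$.

If $N$ is a power of $2$ or of $3$, then $R$ has a clock of period $N$. Adjoin to its ideal $I$ idempotents $e_a$ that record starts and ends. By (K3), we have
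$$K^{\rm inv}(R,R_+)\simeq K^{\rm inv}(R,I)\simeq K^{\rm inv}(\KK^N\oplus I,I),$$
compatibly with $\theta_N$. Over the last ring, conjugation by $\sum e_a\Pi^a$ turns our homomorphism into the diagonal embedding. So $\theta_N$ is multiplication by $N$.

Thus, for $i\le j-2$, the element $x$ is killed by a power of $2$ and by a power of $3$, and $x=0$. Hence $K_i(R)=K_i(R_0)$, which is finite by (K5).
\end{proof}

\section{Finiteness properties of matrix groups}\label{sec:groups}

This section passes from algebras to groups. We treat general linear groups first, and then sandwiches.

\subsection{Volodin spaces of path algebras}
Call a complex of $\ZZ G$-modules \emph{$m$-finite} if it is quasi-isomorphic to a non-negatively graded free complex that is finitely generated in degrees at most $m$.

\begin{lemma}\label{lem:support}
Let $U=1+\bigoplus_{i<j}M_{ij}$ be the unitriangular group of a generalised matrix ring. Let $U_S$ be the subgroup whose rows and columns in $S$ are trivial. For every set of indices $J$ and every $U$-module $\mathcal L$, the complex
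$$C_*(U;\mathcal L)\Big/\sum_{i\in J}C_*(U_{\{i\}};\mathcal L)$$
has no homology in degrees below $|J|/2$.
\end{lemma}

\begin{proof}
This complex is the total cofibre of the cube $S\mapsto C_*(U_S;\mathcal L)$, $S\subset J$. We use induction on the number of nonzero $M_{ij}$. The claim is clear for the trivial group.

Choose $Z=M_{ij}\ne0$ with $j-i$ maximal; it is central. The cube of the groups $ZU_S$ satisfies the bound, by the Hochschild--Serre spectral sequence and the claim for $U/Z$.

The cone of $C_*(U_S;\mathcal L)\to C_*(ZU_S;\mathcal L)$ vanishes unless $S$ meets $\{i,j\}$. In that case $ZU_S=Z\times U_S$, and the cone is $C_*(U_S;Q)$. Here $Q$ is the cone of $\mathcal L\to C_*(Z;\mathcal L)$, whose homology lies in degrees at least $1$.

The total cofibre of these cones is built from cubes indexed by $J\setminus\{i,j\}$, each shifted up at least once. By induction, its homology lies in degrees at least $(|J|-2)/2+2$. The long exact sequence finishes the proof.
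\end{proof}

\begin{proposition}\label{prop:volodin}
Let $F$ be the path algebra of a finite quiver with $r$ arrows, and let $m\ge1$. Put $\lambda=1+r(m+2)$, and suppose that $n\ge2m(4^m\lambda)^{m+1}$. For every homomorphism $\GL_n(F)\to G$, the complex $C_*(X_n(F);\ZZ G)$ is $m$-finite.
\end{proposition}

\begin{proof}
Given an ordering $\sigma$ and \emph{heights} $h_i\in\mathbb N$, let $U(h,\sigma)$ be the finite group of $\sigma$-unitriangular matrices whose $(i,j)$ entry involves only paths of length at most $h_i-h_j$. Every simplex of $X_n(F)$ lies in some $BU(h,\sigma)$, and it admits a least $h$.

The simplices with all heights at most $1$ are finite in number in each dimension. We add the others in stages. At each stage we fix $d\ge1$ and a nonempty set $\Sigma$. We add the simplices whose least heights equal $d+1$ on $\Sigma$ and are at most $d$ elsewhere. The stages are ordered by $d$, and then by $|\Sigma|$. It suffices to show that each stage $(X^+,X^-)$ has no relative homology in degrees at most $m$.

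Let $C(I)$ be the part of the relative chain complex supported on the set of indices $I$. Its main property is the following.

\medskip
\noindent\emph{Claim. If $J\supset I$ and $|J|\ge\lambda|I|$, then $C(I)\to C(J)$ is zero on $H_{\le m}$.}
\medskip

We may assume $\Sigma\subset I$. Put $R=I\setminus\Sigma$. Let $Y$ be the union of the $BU(h,\sigma)$ supported on $I$ with $h=d+1$ on $\Sigma$ and $h\le d$ on $R$. Then $C(I)$ is the chain complex of the pair $(Y,Y^-)$, where $Y^-=Y\cap X^-$. We view simplices as tuples of bases of the left module $F^I$, modulo $\GL_I(F)$. We write a basis as $e=(p,e_R)$, where $p$ is indexed by $\Sigma$.

Define $\tilde Y$ as follows, again modulo $\GL_I(F)$. A vertex is a basis $e$ with a nonempty word of pairs $(a_1,e^1),\dots,(a_k,e^k)$. The $e^i$ are bases, and the $a_i\in\{1,\dots,m+2\}$ are distinct \emph{colours}. A tuple of vertices is a simplex if all the bases occurring form a simplex of $Y$, and all the words have a nonempty initial segment with the same underlying set. Define $\tilde Y^-$ likewise.

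Over a coset of an intersection of groups $U(h,\sigma)$, the words form an $m$-connected complex. Indeed, cover it according to the common initial set. The nerve is the barycentric subdivision of the join of $m+2$ copies of the coset. By Mayer--Vietoris, $H_i(\tilde Y,\tilde Y^-)\to H_i(Y,Y^-)$ is onto for $i\le m$.

Use $J\setminus I$ to provide a $\Sigma$-tuple of new basis vectors $y_{a,x}$ for each colour $a$ and each arrow $x$. Given a vertex, write
$$p^i=Cp^{i'}+\Bigl(b^0+\sum_xx\,b^x\Bigr)e_R,\qquad Cx=xC^x,$$
where $C$ and $b^0$ have weight $0$ and $C^x$ is a matrix over $\KK$. Put
$$t_i=p^i+\sum_xx\,y_{a_i,x},\qquad y_{ii',x}=y_{a_i,x}+C^xy_{a_{i'},x}+b^xe_R.$$
Then
\begin{equation}\label{eq:frames}
t_i=Ct_{i'}+\sum_xx\,y_{ii',x}+b^0e_R,\qquad y_{ii'',x}=y_{ii',x}+C^xy_{i'i'',x}.
\end{equation}

We attach to the vertex a basis of $F^J$, its \emph{frame}. Start from $(p,e_R,y)$ and replace $p$ by $t_1$. For each $i\ge2$, let $i'<i$ be the index with the least colour. Replace $y_{a_i,x}$ by $y_{ii',x}$ if $a_i>a_{i'}$. Otherwise replace $y_{a_{i'},x}$ by $y_{i'i,x}$.

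Take a simplex of $\tilde Y$, and let $h$ be the least heights of its bases. Order $J$ with $\Sigma$ first, then the new indices by decreasing colour, then $R$. Give $i\in\Sigma$ the height $\max(h_i,d)$, and give the new indices over $i$ a height one less. All frames of the simplex and all bases $(p,e_R,y)$ are then related by matrices in the resulting group. This group has the same indices of height $d+1$ as $h$. So the map $(\tilde Y,\tilde Y^-)\to(X^+,X^-)$ is homotopic, as a map of pairs supported on $J$, to the map given by frames.

Now let $A$ be the set of colours of the common initial segment. Give $\Sigma$ the height $d$. Give the new indices with colour in $A\setminus\{\min A\}$ the height $d-1$, and the other new indices the height $d$. Keep $h$ on $R$. We check that any two frames of the simplex are related by a matrix respecting these heights.

By \eqref{eq:frames}, for fixed $e_R$ the vectors with colours in $A\setminus\{\min A\}$ have the same $\KK$-span in every frame. Changing $e_R$ by a matrix $g$ changes $y_{ii',x}$ by $(b^0g)^x$ times the new $e_R$. The $j$th column of $(b^0g)^x$ involves lengths at most $d-1-h_j$, as required. The rows in $\Sigma$ are covered by the first formula of \eqref{eq:frames}. The remaining rows are covered by the previous paragraph.

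So the frames map $\tilde Y$ into the simplices of height at most $d$, which lie in $X^-$. This proves the claim.

\medskip

By Lemma~\ref{lem:support} and Mayer--Vietoris, $C(I)/\sum_{I'\subsetneq I}C(I')$ has no homology below degree $|I|/2$. By induction on $I$, we may thus replace the $C(I)$, compatibly, by free complexes $\bigoplus_{I'\subset I}P_{I'}$ of abelian groups, with $P_I$ in degrees at least $|I|/2$.

We construct a contraction $s$ in degrees $k\le m$ by induction. For a generator $y\in P_I$ of degree $k$ we have $|I|\le2m$, and $s(y)$ will be supported on a set $J_k(I)\supset I$. The cycle $y-s(dy)$ is supported on the union of the at most $4^m$ sets $J_{k-1}(I')$, $I'\subset I$, where $J_{-1}(I')=I'$. By the claim, it bounds on a set $J_k(I)$ that is $\lambda$ times larger. Our bound on $n$ leaves room for all these sets.
\end{proof}

\begin{theorem}\label{thm:GL}
For each $m\ge2$ there is a constant $c(m)$ with the following property. Let $R$ be an $m$-Koszul algebra with at most $g$ arrows, $g\ge2$. Suppose that all square matrices over $R_+$ are nilpotent and that $K_i(R)$ is finite for $1\le i\le m+1$. Then $\GL_n(R)$ is of type $F_m$ for all $n\ge g^{c(m)}$.
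\end{theorem}

\begin{proof}
The ring $R$ is semilocal and finitely presented. By (K1) and (K2), $G=\GL_n(R)$ is finitely presented.

The standard simplicial resolution of $R$ by path algebras has generators $T^k(R_+)$ in degree $k$, where $T$ is the non-unital tensor algebra. The homotopy groups of this simplicial bimodule are the $\Tor^R_{k+1}$. Let $F_\bullet$ be the simplicial subalgebra generated by the generators of weight at most $m+2$. The omitted generators have no homotopy in degrees at most $m+1$. Filtering by the number of factors, we see that $F_\bullet\to R$ is an isomorphism on $\pi_{\le m}$.

The same then holds for the unitriangular groups and their intersections, which are products of copies of the ring. So $|X_n(F_\bullet)|\to X_n(R)$ has no relative homology in degrees at most $m+1$, with coefficients in $\ZZ G$. For $k\le m$, the quiver of $F_k$ has at most $(g(m+2))^{m+3}$ arrows. For a suitable $c(m)$, Proposition~\ref{prop:volodin} and the skeletal filtration show that $C_*(V_n(R))=C_*(X_n(R);\ZZ G)$ is $m$-finite.

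By (K1), $V_n(R)$ has finitely many components and finite homotopy groups in degrees at most $m$. So its homology in these degrees is finitely generated over $\ZZ$. Pass to one component and to its stabiliser $E$, which has finite index in $G$.

If $E$ is of type $FP_k$ with $k<m$, then so are these homology modules. The triangle $\tau_{\ge1}C_*\to C_*\to\ZZ$ then shows that $E$ is of type $FP_{k+1}$. Hence $G$ is of type $FP_m$.
\end{proof}

\subsection{Sandwich groups}
Let $C$ be an algebra such that all square matrices over $C_+$ are nilpotent. Let $\Phi\colon M\to N$ be a map of finitely generated projective right $C$-modules. Then $\Hom_C(N,M)$ is a ring with product $\xi\Phi\eta$. We denote by $G(\Phi)$ its adjoint group, which consists of the invertible elements $1+\xi$.

The \emph{rank} of $\Phi$ is the minimum, over the vertices of $C$, of the rank of $\Phi$ modulo $C_+$ at that vertex.

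\begin{proposition}\label{prop:rank}
Let $n_0\ge1$, and suppose that $\GL_n(C)$ is of type $F_m$ for all $n\ge n_0$. If $\Phi$ has rank at least $n_0+m$, then $G(\Phi)$ is of type $F_m$.
\end{proposition}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial, and then on the number of indecomposable summands of $M\oplus N$.

Put $n=n_0+m$. Then $\Phi$ is the direct sum of the identity of $C^n$ and a map $M_1\to N_1$. If $M_1=N_1=0$, then $G(\Phi)=\GL_n(C)$. Otherwise, after dualising if necessary, we may assume $N_1\ne0$. Choose a vertex $e$ and an element $f\in N_1e$ that is nonzero modulo $C_+$.

For $z\in Me$, put $w(z)=f+\Phi z$. The group $G(\Phi)$ acts on $Me$ by $(1+\xi)z=z+\xi w(z)$. This changes $w(z)$ by the automorphism $1+\Phi\xi$ of $N$.

Let the simplices be the sets $\{z_0,\dots,z_k\}$ for which the $w(z_i)$ are linearly independent modulo $C_+$. This is the independence complex of a matroid of rank at least $n+1$, so it is $(n-1)$-connected.

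The $w(z_i)$ span a summand of $N$ isomorphic to $(eC)^{k+1}$. So the subgroup $1+\Hom_C(N,MC_+)$ is transitive on the ordered simplices with given reductions modulo $C_+$. Hence the action is cocompact.

The pointwise stabiliser of a simplex is $G(\Phi')$, where $\Phi'\colon M\to N/\sum w(z_i)C$. This map has rank at least $n-k$. For $k\ge1$, the stabiliser is of type $F_{m-k}$ by the first induction. For $k=0$, it is of type $F_m$ by the second. Brown's criterion applies.
\end{proof}

\subsection{The periodic group}
\begin{theorem}\label{thm:main}
The group $G=1+(B_1)_+$ is an infinite residually finite $2$-group of type $F_\infty$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:nil} and the identity $(1+a)^{2^k}=1+a^{2^k}$, the set $G$ is a $2$-group. It is infinite by Proposition~\ref{prop:tower}. The normal subgroups $1+(B_1)_{\ge w}$ have finite index and trivial intersection.

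Fix $m\ge2$ and a large odd $j$, and put $C=C_j$. By Lemma~\ref{lem:fixed}, Propositions~\ref{prop:tower}, \ref{prop:nil} and~\ref{prop:K}, and Theorem~\ref{thm:GL}, the group $\GL_n(C)$ is of type $F_m$ for all $n\ge n_0=2^{c(m)s_j^3}$.

The vertices of $B_j=A_j$ are pairs $(o,Q)$, where $o$ is a vertex of $C$ and $Q$ is a set of dummy tokens. By Theorem~\ref{thm:linear}, forgetting $Q$ embeds $(o,Q)B_j(o',Q')$ in $oCo'$, compatibly with products. It is onto if $Q'\subset Q$. Otherwise its image consists of the elements that involve a horizontal step.

Take $X$ and $Y$ from Proposition~\ref{prop:sandwich}, and regard them as $C_0$-modules by forgetting $Q$. The pairing $\langle y,1,x\rangle$ defines a map $\Phi\colon X\otimes C\to Y^*\otimes C$, whose associated ring is $X\otimes C\otimes Y$. The nil ring $X\otimes(B_j)_{\ge c}\otimes Y$ has finite index both in this ring and in $(B_1)_+$. A subring of finite index contains an ideal of finite index \cite{Le}. Hence $G$ is commensurable with $G(\Phi)$.

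It remains to estimate the rank of $\Phi$. Fix a vertex $o$ of $C$ and a set $H$ of $2W_{j-1}+1$ dummy tokens. For each $Q$ disjoint from $H$, the vertical element from $(o,Q\cup H)$ to $(o,Q)$ has weight $|H|$, and it maps to the idempotent $o$ of $C$. By Proposition~\ref{prop:sandwich}, there are $y_Q\in(o,Q\cup H)Y$ and $x_Q\in X(o,Q)$ such that $\langle y_Q,1,x_Q\rangle$ is nonzero modulo $C_+$.

On the other hand, $\langle y_Q,1,x_{Q'}\rangle$ lies in $C_+$ unless $Q'\subset Q$. So these entries form a triangular matrix with nonzero diagonal modulo $C_+$. Thus $\Phi$ has rank at least $2^{s_j^4-|H|}$, which exceeds $n_0+m$ for large $j$.

By Proposition~\ref{prop:rank}, $G$ is of type $F_m$. Since $m$ was arbitrary, $G$ is of type $F_\infty$.
\end{proof}

\begin{thebibliography}{CMM21}

\bibitem[BV73]{BV} J.~M. Boardman and R.~M. Vogt, \emph{Homotopy invariant algebraic structures on topological spaces}, Lecture Notes in Math. 347, Springer, 1973.

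\bibitem[Bro82]{Br82} K.~S. Brown, \emph{Cohomology of groups}, Springer, 1982.

\bibitem[Bro87]{Br87} K.~S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra \textbf{44} (1987), 45--75.

\bibitem[Bur02]{Bu} W.~Burnside, \emph{On an unsettled question in the theory of discontinuous groups}, Quart. J. Pure Appl. Math. \textbf{33} (1902), 230--238.

\bibitem[CMM21]{CMM} D.~Clausen, A.~Mathew and M.~Morrow, \emph{$K$-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. \textbf{34} (2021), 411--473.

\bibitem[DGM13]{DGM} B.~I. Dundas, T.~G. Goodwillie and R.~McCarthy, \emph{The local structure of algebraic $K$-theory}, Springer, 2013.

\bibitem[DRS12]{DRS} B.~Durand, A.~Romashchenko and A.~Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. \textbf{78} (2012), 731--764.

\bibitem[Gol64]{Go} E.~S. Golod, \emph{On nil-algebras and finitely approximable $p$-groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 273--276.

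\bibitem[Gri80]{Gr} R.~I. Grigorchuk, \emph{On Burnside's problem on periodic groups}, Funct. Anal. Appl. \textbf{14} (1980), 41--43.

\bibitem[IK14]{IK} I.~Ivanov-Pogodaev and A.~Kanel-Belov, \emph{Construction of infinite finitely presented nilsemigroup}, arXiv:1412.5221.

\bibitem[vdK76]{vdK} W.~van der Kallen, \emph{Injective stability for $K_2$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{9} (1976), 503--515.

\bibitem[KM99]{KM} S.~Krsti\'c and J.~McCool, \emph{Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra \textbf{141} (1999), 175--183.

\bibitem[LT19]{LT} M.~Land and G.~Tamme, \emph{On the $K$-theory of pullbacks}, Ann. of Math. \textbf{190} (2019), 877--930.

\bibitem[Lew67]{Le} J.~Lewin, \emph{Subrings of finite index in finitely generated rings}, J. Algebra \textbf{5} (1967), 84--88.

\bibitem[LV12]{LV} J.-L. Loday and B.~Vallette, \emph{Algebraic operads}, Springer, 2012.

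\bibitem[NA68]{NA} P.~S. Novikov and S.~I. Adian, \emph{Infinite periodic groups I--III}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{32} (1968).

\bibitem[OS03]{OS} A.~Yu. Ol'shanskii and M.~V. Sapir, \emph{Non-amenable finitely presented torsion-by-cyclic groups}, Publ. Math. IH\'ES \textbf{96} (2003), 43--169.

\bibitem[Ope26a]{O1} OpenAI, \emph{An infinite finitely presented periodic group}, preprint, 23 September 2026, github.com/openai/math.

\bibitem[Ope26b]{O2} OpenAI, \emph{An infinite finitely presented residually finite $2$-group}, preprint, 5 October 2026, github.com/openai/math.

\bibitem[Qui72]{Qu} D.~Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. \textbf{96} (1972), 552--586.

\bibitem[Sti82]{St} J.~Stienstra, \emph{Operations in the higher $K$-theory of endomorphisms}, Current trends in algebraic topology, CMS Conf. Proc. 2, Amer. Math. Soc., 1982, 59--115.

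\bibitem[Sus81]{Su81} A.~A. Suslin, \emph{On the equivalence of $K$-theories}, Comm. Algebra \textbf{9} (1981), 1559--1566.

\bibitem[Sus82]{Su82} A.~A. Suslin, \emph{Stability in algebraic $K$-theory}, Lecture Notes in Math. 966, Springer, 1982, 304--333.

\bibitem[Wei87]{We} C.~A. Weibel, \emph{Module structures on the $K$-theory of graded rings}, J. Algebra \textbf{105} (1987), 465--483.

\end{thebibliography}
\end{document}
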